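\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pp}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\nn}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\ee}{\mathbf{e_3}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Blow-up for the harmonic map flow by the maximum principle]
{Blow-up at prescribed points for the harmonic map flow into $S^2$
by the maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of D\'avila, del Pino and Wei on
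singularity formation for the flow
\[
u_t=\Delta u+|\nabla u|^2u
\]
of maps from a bounded planar domain into $S^2$. Blow-up can be placed at any
$k$ points and at any small time $T$, with one bubble of degree one and size
asymptotic to $\kappa_j(T-t)/|\log(T-t)|^2$ at the $j$-th point. The equation
is never linearized. An explicit barrier controls the antiholomorphic
derivative of $u$, an explicit solution of the backward heat equation gives the
rate, and Brouwer degree selects the initial datum from an explicit family with
$6k$ real parameters.
\end{abstract}

\maketitle

\section{Introduction and main result}

Throughout, $\Omega\subset\R^2$ is a smooth bounded domain, $S^2$ is the unit
sphere of $\R^3$ and $\ee=(0,0,1)$. We study maps
$u:\bar\Omega\times[0,T)\to S^2$ that evolve by the \emph{harmonic map flow}
\begin{equation}\label{flow}
\left\{
\begin{aligned}
u_t&=\Delta u+|\nn u|^2u&&\text{in }\Omega\times(0,T),\\
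u&=\ee&&\text{on }\pp\Omega\times(0,T),\\
u(\cdot,0)&=u_0&&\text{in }\Omega .
\end{aligned}\right.
\end{equation}
By the work of Struwe \cite{Struwe} and Chang \cite{Chang}, a smooth solution
can break down only through concentration of the energy
$\frac12\int|\nn u|^2$ at finitely many points. The concentrated energy is
carried by rescaled harmonic spheres, or \emph{bubbles}; see Qing \cite{Qing},
Ding--Tian \cite{DT} and Qing--Tian \cite{QT}. The basic bubble is
\[
W(x)=\frac1{1+|x|^2}\begin{pmatrix}2x\\|x|^2-1\end{pmatrix},
\qquad W(\infty)=\ee,\qquad \frac12\int_{\R^2}|\nn W|^2=4\pi .
\]

Chang, Ding and Ye \cite{CDY} showed that finite time blow-up does occur for
1-corotational maps, for which \eqref{flow} becomes a scalar radial equation.
In that class van den Berg, Hulshof and King \cite{BHK} predicted the size
$(T-t)/|\log(T-t)|^2$ for the bubble, and Rapha\"el and Schweyer \cite{RS}
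constructed solutions with this rate. D\'avila, del Pino and Wei removed the
symmetry assumption. Our purpose is to give a new proof of their main result,
\cite[Theorem~1]{DPW}. We write $e^{J\alpha}$ for the rotation of angle
$\alpha$ about the third axis.

\begin{theorem}[D\'avila--del Pino--Wei]\label{main}
Let $q_1,\dots,q_k$ be distinct points of $\Omega$. For every sufficiently
small $T>0$ there is a smooth $u_0:\bar\Omega\to S^2$ for which the solution of
\eqref{flow} is smooth on $\bar\Omega\times[0,T)$ and has
$\{q_1,\dots,q_k\}$ as its blow-up set at time $T$. Moreover, there are
$\kappa_j^*>0$, $\alpha_j^*\in\R$ and $u_*\in H^1(\Omega)\cap C(\bar\Omega)$
such that
\begin{equation}\label{expansion}
u(x,t)-u_*(x)-\sum_{j=1}^k e^{J\alpha_j^*}
\Big[W\Big(\frac{x-q_j}{\la_j(t)}\Big)-W(\infty)\Big]\ \to\ 0
\quad\text{as }t\uparrow T,
\end{equation}
both in $H^1(\Omega)$ and uniformly, with
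\[
\la_j(t)=\kappa_j^*\,\frac{T-t}{|\log(T-t)|^2}\,(1+o(1)).
\]
Consequently
$\frac12|\nn u(\cdot,t)|^2\rightharpoonup
\frac12|\nn u_*|^2+4\pi\sum_j\delta_{q_j}$ as measures.
\end{theorem}

The proof in \cite{DPW} is by inner-outer gluing. It requires a mode by mode
solvability theory for the flow linearized at $W$, an approximate inverse for a
nonlocal operator acting on the scale and the rotation angle, and Lipschitz
estimates for several nested fixed point problems. To our knowledge the later
constructions without symmetry follow the same scheme. See Wei, Zhang and Zhou
\cite{WZZ} for the Landau--Lifshitz--Gilbert equation, and D\'avila and Van
Steirteghem \cite{DV} for a recent use of the method to prove stability of $W$.

We need none of these ingredients. We work instead with the
\emph{antiholomorphic derivative}
\begin{equation}\label{defv}
v=\pp_1u-u\times\pp_2u ,
\end{equation}
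which vanishes on $W$ and on all its translations, dilations and rotations. Its
length satisfies the scalar inequality
\[
(\pp_t-\Delta)|v|\le\tfrac12\big(|v|^2-|\nn u|^2\big)|v| .
\]
A bubble therefore absorbs $v$, and an explicit barrier gives a bound of the
sharp order. Given this bound, Cauchy's formula describes the solution, and the
rate follows from two integrations by parts in the radial variable. The outside
tools are local existence, classical linear estimates and Brouwer degree. The
further theorems of \cite{DPW}, on stability and on reverse bubbling, are not
considered here.

Several of the ideas are borrowed. The inequality for $|v|$ is the split
Bochner formula, found in Schoen--Yau \cite{SY} for harmonic maps and in
Liu--Yang \cite{LY} for the flow; the study of almost holomorphic flows goes
back to Topping \cite{Topping}. The closest work in method is that of Song and
Waldron \cite{SW}. They used the formula to keep $v$ bounded up to a singular
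time, and combined this with the stress-energy identity to bound the bubble
scale by $O(T-t)$ and to exclude necks. He, Li and Song \cite{HLS} have refined
that analysis. In \cite{SW} the absorption term is discarded, whereas here it
drives the construction. For equivariant maps, $v$ is the unknown used by
Guan--Gustafson--Tsai \cite{GGT} and Gustafson--Nakanishi--Tsai \cite{GNT}, and
its linearization underlies the energy estimates of Rodnianski--Sterbenz
\cite{RodS} and of \cite{RS}. From \cite{DPW} we take the use of one complex
parameter for scale and rotation, and the insight that the collapse is caused
by a background field of negative divergence. The last step is a shooting
argument of Wa\.zewski type, as used for blow-up by Merle \cite{Merle} and
Merle--Zaag \cite{MZ}. What we believe to be new is the barrier of
\S\ref{secBarrier}, the derivation of the rate in \S\ref{secReduced}, and the
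fact that these suffice for the construction.

\section{The stereographic coordinate and the ansatz for the initial datum}
\label{secAnsatz}

We identify $\R^2$ with $\C$ and write $\pp=\frac12(\pp_1-i\pp_2)$,
$\db=\frac12(\pp_1+i\pp_2)$. We describe $u$ by a function $w$ with values in
$\C\cup\{\infty\}$, through
\[
u=\Pi(w),\qquad
\Pi(w)=\frac1{1+|w|^2}\begin{pmatrix}2\bar w\\1-|w|^2\end{pmatrix}.
\]
Then $\Pi(0)=\ee$, and a bubble is a simple pole:
$e^{J\alpha}W(x/\la)=\Pi(\la e^{-i\alpha}/x)$. The map $\Pi$ is conformal, and
its differential takes multiplication by $i$ to $-u\times$. Wherever $w$ is
finite we set $f=\db w$, and \eqref{flow} and \eqref{defv} read
\begin{equation}\label{eqw}
w_t=4\,\pp f-\frac{8\,\bar w\,\pp w}{1+|w|^2}\,f,
\qquad v=2\,\Pi'(w)f,\qquad |v|=\frac{4|f|}{1+|w|^2}.
\end{equation}
The formula
$|\Pi(z)-\Pi(z')|=2|z-z'|(1+|z|^2)^{-1/2}(1+|z'|^2)^{-1/2}$ shows that $\Pi$
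and $W$ are $2$-Lipschitz and that $|\Pi(az)-\Pi(z)|\le2|a-1|$. Hence
\begin{equation}\label{mobius}
\Big|\Pi\Big(\frac a{y-b}\Big)-W(y)\Big|\le2|a-1|+2|b|
\qquad(a\ne0).
\end{equation}

\subsection*{Notation}
Theorem \ref{main} is invariant under parabolic scaling, so we assume that the
closed discs $\bar B_3(q_j)$ are disjoint and contained in $\Omega$. We use
throughout the explicit functions
\[
\sigma=T-t,\qquad s=|\log\sigma|,\qquad \la=\frac\sigma{s^2},
\]
for which $\dot s=1/\sigma$ and $\dot\la=-s^{-2}-2s^{-3}$, and
\[
d(x,t)=\la+\min_j|x-q_j|,\qquad
U(x,t)=\ee+\sum_{j=1}^k\Big[W\Big(\frac{x-q_j}\la\Big)-\ee\Big].
\]
Note that $|\nn U|\le C/d$. When working near one point $q_j$ we place the
origin there, write $x=re^{i\theta}$, and often drop the index $j$. The mean of
a function $F$ over the circle of radius $r$ is denoted by $\av F(r,t)$.

Constants $C$ depend only on $\Omega$ and the points $q_j$. A number
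$\delta\in(0,\frac14)$ with the same dependence will be fixed in Lemma
\ref{lemReg}, and $\ve=\delta/8$. The time $T$ is always taken small in terms
of these quantities. In particular $s$ is large.

\subsection*{The initial data}
Let $\eta$ be a smooth radial cut-off, equal to $1$ in $B_2$ and compactly
supported in $B_3$. We give $\C^{3k}$ the maximum norm and call $\mathcal D$
its closed unit ball. For $\zeta=(\zeta_{j1},\zeta_{j2},\zeta_{j3})_j\in
\mathcal D$ we set
\[
p_j^0=\la(0)(1+\ve\zeta_{j1}),\qquad \xi_j^0=\ve\la(0)\zeta_{j2},\qquad
c_j^0=T^{3/8}\zeta_{j3}.
\]
We let $u_0=\Pi(w_0)$, where $w_0=0$ outside the discs $B_3(q_j)$ and, in the
coordinate centered at $q_j$,
\begin{equation}\label{data}
w_0(x)=\eta(x)\Big[\,c_j^0+\frac{p_j^0}{x-\xi_j^0}
-\frac{\bar x}{4|\log T|^2}\log\Big(1+\frac{r^2}{T^2}\Big)\Big].
\end{equation}
In $B_2$, away from the pole, $f_0=\db w_0$ is the smooth radial function
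\begin{equation}\label{f0}
f_0=-\frac1{4|\log T|^2}
\Big[\log\Big(1+\frac{r^2}{T^2}\Big)+\frac{r^2}{T^2+r^2}\Big].
\end{equation}

\begin{lemma}\label{lemData}
The map $u_0$ is smooth and depends smoothly on $\zeta$. At $t=0$ we have, with
$C$ independent of $\delta$,
\[
|u-U|\le\tfrac34\delta,\qquad
d^m|\nn^mu|+d^{m-1}|\nn^{m-1}v|\le C\quad(m=1,2,3).
\]
\end{lemma}

\begin{proof}
In $B_3$ we have $w_0=p^0/(x-\xi^0)+O(1/|\log T|)$, so \eqref{mobius} gives
$|u_0-U|\le\delta/2+C/|\log T|$. For $r\ge\la(0)$ we read off
$r^m|\nn^mw_0|\le C$ from \eqref{data}. For $|y|\le1$ we have
\[
\frac1{w_0(\la(0)y)}=\frac{y-\ve\zeta_2}{1+\ve\zeta_1+(y-\ve\zeta_2)e(y)}
\]
with $e$ smooth and small in $C^3$. This proves the assertions on $u_0$. By
\eqref{f0} and \eqref{data}, $d^{m-1}|\nn^{m-1}f_0|\le C$. The bounds on $v$
follow from \eqref{eqw}, because $\Pi'(w)1$ and $\Pi'(w)i$ extend to smooth
vector fields on $S^2$.
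\end{proof}

\subsection*{Trapped solutions and their parameters}
From now on $u$ is the solution of \eqref{flow} with one of these initial data.

\begin{definition}
The solution is \emph{trapped} on $[0,\bar t\,]$, where $0\le\bar t<T$, if it
is smooth on $\bar\Omega\times[0,\bar t\,]$ and satisfies there
\begin{equation}\label{trap}
|u-U|\le\delta,\qquad |c_j(t)|\le\sigma^{3/8}\quad(j=1,\dots,k),
\end{equation}
with $c_j$ defined in \eqref{param} below.
\end{definition}

In $B_3$ we have $U=W(x/\la)+O(\la)$. The first condition in \eqref{trap}
therefore gives $u\cdot\ee\ge-\frac12$, and so
\begin{equation}\label{wbounded}
|w|\le2\qquad\text{for }\la\le r\le3 .
\end{equation}
Under that condition alone we can define three smooth complex functions of $t$:
\begin{equation}\label{param}
\begin{gathered}
p_j=\frac2s\int_\sigma^1\av{xw}\,e^{-\frac{sr^2}{4\sigma}}\,\frac{dr}r,\qquad
\xi_j=\frac1{8\pi}\int x\,\eta\Big(\frac x{\sqrt\sigma}\Big)|\nn u|^2\,dx,\\
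c_j=\av w(\sqrt\sigma,t).
\end{gathered}
\end{equation}
They measure the residue, the position of the pole and the constant term in
$w\approx c_j+p_j/(x-\xi_j)$. Since $c_j(0)=c_j^0$, each of our solutions is
trapped at $t=0$.

We write $o(1)$ for a quantity that tends to zero with $\sigma$, uniformly over
all $T$, all $\zeta$ and all trapped solutions. As $\sigma\le T$, such a
quantity is small at all times if $T$ is small.

\begin{remark}
The rate can be anticipated by the following formal argument, which is not used
in the proof. Outside the bubble $f$ nearly solves the heat equation, and
\eqref{eqw} gives $\dot p\approx2r\pp_r\av f$. Absorption makes $f$ negligible
at the edge of the bubble. If the bubble has size $\sigma$ up to logarithms, we
thus expect $f\approx\frac12\dot p\log(r/\sigma)$ for
$\sigma\le r\lesssim\sqrt\sigma$. Now
\[
\frac1{4\pi\sigma}\,e^{-\frac{r^2}{4\sigma}}\log\frac r\sigma ,
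\]
the Appell transform of $\log r$, solves the backward heat equation for $r>0$
and vanishes at $r=\sigma$. Its integral against $f$ over $r>\sigma$ should be
almost constant in time. This integral is about $s^2\dot p/8$, whence
$\dot p\approx-\kappa/s^2$.
\end{remark}

\subsection*{Classical facts}
We shall use the following results.

\smallskip\noindent
{\bf (F1)} \emph{Local existence} \cite{Hamilton,Chang}. If $u_0$ is smooth and
equals $\ee$ near $\pp\Omega$, then \eqref{flow} has a unique maximal solution,
smooth on $\bar\Omega\times[0,T_{\max})$. If $T_{\max}<\infty$, then $\nn u$ is
unbounded. On compact subintervals of $[0,T_{\max})$, $u$ and $\nn u$ depend
continuously on $u_0$ in the uniform norm.

\smallskip\noindent
{\bf (F2)} \emph{Local $L^p$ and Schauder estimates} \cite[Chapter IV]{LSU}.
Let $\Omega'$ be a dilation of $\Omega$ by a factor at least $L>0$, let
$x_0\in\bar\Omega'$, and put
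\[
Q_\varrho=\{(x,t)\in\bar\Omega'\times[0,t_0]:\ |x-x_0|\le\varrho,\
t_0-t\le\varrho^2\}.
\]
Let $\phi:Q_1\to\R^3$ be smooth, and constant on the part of $Q_1$ over
$\pp\Omega'$. Suppose that $|\phi|\le M$ and
$|\phi_t-\Delta\phi|\le M(1+|\nn\phi|)$, and that the $C^2$ norm of $\phi$ on
$Q_1\cap\{t=0\}$ is at most $M$. Then $\phi$ and $\nn\phi$ are bounded in
$C^{1/2,1/4}(Q_{1/2})$ in terms of $M,L,\Omega$. If $M$ also bounds
$\phi_t-\Delta\phi$ in this H\"older space and the initial values in $C^3$,
then $\nn^2\phi(x_0,t_0)$ is bounded in the same terms.

\smallskip\noindent
{\bf (F3)} \emph{The Calder\'on--Zygmund estimate} \cite[Chapter 4]{AIM}. The
Cauchy transform $F\mapsto\frac1\pi\int_{B_2}F(z)(x-z)^{-1}d^2z$ is bounded
from $L^\infty(B_2)$ to $W^{1,8}(B_1)$.

\medskip
In \S\ref{secBarrier} we estimate $v$ for trapped solutions. In
\S\ref{secNeck} we deduce their shape at each fixed time, and in
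\S\ref{secReduced} we find the evolution of $p_j$, $\xi_j$ and $c_j$. In
\S\ref{secFinal} we choose $\zeta$ so that the solution stays trapped until
time $T$, and prove Theorem~\ref{main}.

\section{The antiholomorphic derivative and its barrier}\label{secBarrier}

We include the short derivation of the Bochner formula.

\begin{lemma}\label{lemBochner}
For a smooth solution of the flow we have
\begin{equation}\label{vlinear}
|u_t|\le2|\nn v|,\qquad
|v_t-\Delta v|\le2|\nn u||\nn v|+2|\nn u|^2|v|,
\end{equation}
and, wherever $v\ne0$,
\begin{equation}\label{bochner}
(\pp_t-\Delta)|v|\le\tfrac12\big(|v|^2-|\nn u|^2\big)|v| .
\end{equation}
\end{lemma}

\begin{proof}
Write $u_i=\pp_iu$. For a field $X$ orthogonal to $u$ let $IX=u\times X$ and
$D_\alpha X=\pp_\alpha X+(X\cdot u_\alpha)u$, where $\alpha=1,2,t$. Then
$I^2=-1$, $D_\alpha I=ID_\alpha$ and $D_\alpha u_\beta=D_\beta u_\alpha$. With
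$\omega=u\cdot(u_1\times u_2)$ we have
\[
[D_1,D_2]X=(X\cdot u_2)u_1-(X\cdot u_1)u_2=-\omega IX,\qquad
|v|^2=|\nn u|^2+2\omega .
\]
The flow reads $u_t=D_1u_1+D_2u_2=(D_1+ID_2)v$, which gives the first bound.
Moreover
\[
D_tv=(D_1-ID_2)u_t=(D_1-ID_2)(D_1+ID_2)v=(D_1^2+D_2^2)v+\omega v .
\]
Taking the scalar product with $v$ and using $|\pp_i|v||\le|D_iv|$ we get
\eqref{bochner}. In ordinary derivatives the last equation is
$v_t-\Delta v=\sum_i[2(\pp_iv\cdot u_i)u+(v\cdot u_i)u_i]+\omega v$, which
gives the remaining bound.
\end{proof}

In the rest of this section, and in \S\ref{secNeck} and \S\ref{secReduced}, the
solution is trapped on $[0,\bar t\,]$ and all estimates refer to that interval.
The constants do not depend on $\bar t$.

\begin{lemma}\label{lemReg}
If $\delta$ is fixed sufficiently small, then
\begin{gather}
d\,|\nn u|+d^2|\nn^2u|\le C\quad\text{in }\bar\Omega,\label{grad}\\
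|\nn u|\ge1/\la\quad\text{in each }\bar B_\la(q_j),\label{lower}\\
|v|+d\,|u_t|\le C\quad\text{in }\bar\Omega.\label{vbounded}
\end{gather}
\end{lemma}

\begin{proof}
We use the usual rescaling at a maximum point. Let $M$ be the maximum of
$d|\nn u|$ on $\bar\Omega\times[0,\bar t\,]$, attained at $(x_0,t_0)$, and
suppose $M\ge2$. Put $\varrho=d(x_0,t_0)/M$. The function $d$ is $1$-Lipschitz
in $x$ and decreasing in $t$, so $d\ge d(x_0,t_0)/2$ and $|\nn u|\le2/\varrho$
for $|x-x_0|\le\varrho$, $t\le t_0$. After parabolic rescaling by $\varrho$,
(F2) and Lemma \ref{lemData} bound the H\"older norm of the gradient, which has
length $1$ at the center. The oscillation of $u(\cdot,t_0)$ on
$B_\varrho(x_0)\cap\Omega$ is therefore at least some $\gamma>0$ independent of
$\delta$. By \eqref{trap} this oscillation is at most $2\delta+C/M$. For
$\delta\le\gamma/4$ we conclude that $M\le C$. Both parts of (F2), applied at
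scale $d/2$, now give \eqref{grad}, with $C$ independent of $\delta$.

On $B_2$ the function $u(q_j+\la y,t)-W(y)$ is bounded by $2\delta$, and by $C$
in $C^2$. By interpolation its gradient is at most $C\sqrt\delta$ on
$\bar B_1$, where $|\nn W|\ge\sqrt2$. We fix $\delta$ so that \eqref{lower}
follows.

By \eqref{grad} and Lemma \ref{lemData}, $|v|<C_1$ on the parabolic boundary of
$\Omega\times(0,\bar t\,]$ for some constant $C_1$. By \eqref{bochner} and the
maximum principle, $|v|$ stays below the solution of $\dot m=m^3$, $m(0)=C_1$.
Thus $|v|\le2C_1$ for small $T$. At points of $B_1(q_j)$ we apply (F2) to $v$
at scale $d/2$, using \eqref{vlinear}, \eqref{grad} and Lemma \ref{lemData},
and obtain $|u_t|\le2|\nn v|\le C/d$. At the other points this bound on $u_t$
follows from \eqref{grad} and the equation.
\end{proof}

We now take advantage of the absorption provided by \eqref{lower}.

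\begin{prop}\label{propBarrier}
Around each $q_j$ we have
\begin{equation}\label{vsharp}
|v|\le\frac Cs\Big(1+\frac{r^2}\sigma\Big)\quad\text{for }r\le1,\qquad
|v|\le C\,\frac{\log s}{s^2}\quad\text{for }r=\sigma .
\end{equation}
\end{prop}

\begin{proof}
Fix a smooth nondecreasing function $\Lambda\ge-1$ on $[0,\infty)$ with
$\Lambda(z)=\log z$ for $z\ge1$. For a constant $K\ge3$ to be chosen, define
\[
\Psi=\mu\,\ell+\frac{\rho}{s^3},\qquad
\mu=s^{-2}-s^{-5/2},\qquad
\ell=K+\Lambda\Big(\frac{r^2}{\la^2}\Big),\qquad \rho=\frac{r^2}\sigma .
\]
We have $K-1\le\ell\le K$ for $r\le\la$, and
\begin{equation}\label{ell}
\ell=s+4\log s+K+\log\rho\qquad\text{for }r\ge\la .
\end{equation}
In particular $\ell=K+4\log s$ at $r=\sigma$. So $\Psi$ obeys both bounds in
\eqref{vsharp}, and it suffices to show that $|v|<2\Psi$ for $r\le1$.

Let $C_0$ be a bound for $\frac12|v|^2$. We claim that
\begin{equation}\label{super}
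\big(\pp_t-\Delta+\tfrac12|\nn u|^2-C_0\big)\Psi>0\qquad\text{for }r\le1 .
\end{equation}
We will use that
\[
-2s^{-3}\le\sigma\dot\mu\le0,\qquad 2\mu+s\,\sigma\dot\mu=\tfrac12s^{-5/2}.
\]

For $r\le\la$ we have $\ell_t\ge0$ and $(\rho/s^3)_t\ge0$, so
$\Psi_t\ge-\Psi/\sigma$. Also
$\Delta\Psi\le C\mu\la^{-2}\le C(K-1)^{-1}\la^{-2}\Psi$, with $C$ independent
of $K$. We fix $K$ so that $\Delta\Psi\le\frac14\la^{-2}\Psi$. By
\eqref{lower}, the left side of \eqref{super} is then at least
$(\frac14\la^{-2}-\sigma^{-1}-C_0)\Psi>0$.

For $r\ge\la$ we have $\Delta\ell=0$ and $\sigma\ell_t=2+4/s\ge2$. Using
\eqref{ell} we find, for large $s$,
\begin{align*}
\sigma(\pp_t-\Delta)\Psi
&\ge2\mu+s\,\sigma\dot\mu+(\ell-s)\,\sigma\dot\mu
+s^{-3}\big[(1-\tfrac3s)\rho-4\big]\\
&\ge\tfrac12s^{-5/2}
+s^{-3}\big[(1-\tfrac3s)\rho-2\log_+\rho-8\log s-2K-4\big]\\
&\ge\tfrac12s^{-3}(1+\rho).
\end{align*}
Since $\Psi\le C(1+\rho)/s$, this gives
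$(\pp_t-\Delta)\Psi\ge\Psi/(C\sigma s^2)>C_0\Psi$, and \eqref{super} is proved.

At $r=1$ we have $\Psi\ge1/(\sigma s^3)>|v|$. At $t=0$, \eqref{eqw} and
\eqref{f0} give
$|v|\le s^{-2}(2+\log_+(r^2/\la^2))\le s^{-2}\ell<2\Psi$. A first contact
between $|v|$ and $2\Psi$ would thus be interior, and is excluded by
\eqref{bochner} and \eqref{super}.
\end{proof}

\section{The neck and the bubble}\label{secNeck}

By \eqref{wbounded}, \eqref{eqw} and Lemma \ref{lemReg}, around each $q_j$ we
have
\begin{equation}\label{wcrude}
|f|\le C|v|\le C,\qquad r|\nn w|+r^2|\nn^2w|+r|w_t|\le C
\qquad\text{for }\la\le r\le2 .
\end{equation}

\begin{lemma}\label{lemNeck}
We have
\begin{gather}
|w|\le C\Big(\frac\la r+r^{3/4}+\sigma^{3/8}\Big)
\qquad\text{for }\la\le r\le1,\label{neck}\\
\int_{r_1<r<r_2}|\nn u|^2\,dx\le C\Big(\frac{\la^2}{r_1^2}+r_2^{3/2}\Big)
\qquad\text{for }2\la\le r_1<r_2\le1 .\label{neckEnergy}
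\end{gather}
\end{lemma}

\begin{proof}
The Cauchy--Pompeiu formula in the annulus $\la<r<2$ gives $w=H+h$, where
\begin{align*}
H(x)&=\frac1{2\pi i}\oint_{|z|=\la}\frac{w(z)}{x-z}\,dz,\\
h(x)&=\frac1{2\pi i}\oint_{|z|=2}\frac{w(z)}{z-x}\,dz
+\frac1\pi\int_{\la<|z|<2}\frac{f(z)}{x-z}\,d^2z .
\end{align*}
For $r\ge2\la$ we have $|H|+r|\nn H|\le C\la/r$ and $\av H=0$. By (F3), $h$ is
bounded in $W^{1,8}(B_1)$, hence in $C^{3/4}(\bar B_1)$. Since
$\av h(\sqrt\sigma)=c$, \eqref{trap} gives $|h|\le C(r^{3/4}+\sigma^{3/8})$.
This proves \eqref{neck}, the range $r\le2\la$ being covered by
\eqref{wbounded}. H\"older's inequality gives
$\int_{B_{r_2}}|\nn h|^2\le Cr_2^{3/2}$, and \eqref{neckEnergy} follows because
$|\nn u|\le2|\nn w|$.
\end{proof}

The residue is described by the circular means
\[
P=\av{xw},\qquad g=\av f,\qquad
n=\Big\langle\frac{8\,x\,\bar w\,\pp w}{1+|w|^2}\,f\Big\rangle,
\qquad\la\le r\le1 .
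\]
Since $2x\pp=r\pp_r-i\pp_\theta$ and $2\bar x\db=r\pp_r+i\pp_\theta$, the
definition of $f$ and equation \eqref{eqw} give the exact identities
\begin{equation}\label{system}
P_r=2rg,\qquad P_t=2rg_r-n .
\end{equation}
From \eqref{vsharp}, \eqref{wcrude} and \eqref{neck} we get
\begin{equation}\label{gn}
\begin{gathered}
|g|\le\frac Cs\Big(1+\frac{r^2}\sigma\Big),\qquad
|g(\sigma,t)|\le C\frac{\log s}{s^2},\\
|n|\le C\Big(\frac\la r+r^{3/4}+\sigma^{3/8}\Big).
\end{gathered}
\end{equation}
We have $|P(\la,t)|\le2\la$. Integrating the first identity in \eqref{system}
and using $r^2/s=\la\,sr^2/\sigma$, we find
\begin{equation}\label{Pbound}
|P(r,t)-P(\la,t)|\le C\la\,\frac{sr^2}\sigma\Big(1+\frac{sr^2}\sigma\Big).
\end{equation}
As $\int_\sigma^1e^{-sr^2/4\sigma}\,dr/r=\frac s2+O(\log s)$, the definition of
$p$ yields
\begin{equation}\label{pP}
p(t)=P(\la,t)+O\Big(\la\,\frac{\log s}s\Big),\qquad |p|\le C\la .
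\end{equation}

\begin{lemma}\label{lemBubble}
For each fixed $R$,
\begin{equation}\label{profile}
\Big\|\,u(q_j+\la y,t)-\Pi\Big(\frac{p_j(t)}{\la y-\xi_j(t)}\Big)
\Big\|_{C^1(\{|y|\le R\})}=o(1).
\end{equation}
Moreover $|p_j(0)-p_j^0|+|\xi_j(0)-\xi_j^0|=o(1)\,\la(0)$.
\end{lemma}

\begin{proof}
Take any sequence of trapped solutions and times with $\sigma\to0$. It is
enough to prove the assertions along a subsequence. By \eqref{grad} we may
assume that $u(\la y,t)$ converges in $C^1_{\rm loc}(\C)$ to a map $\Pi(m(y))$.
Since $\la|v|\to0$, the function $m$ is holomorphic with values in
$\C\cup\{\infty\}$. By \eqref{neck}, $|m|\le C/|y|$ for $|y|\ge1$, so $m$ is
rational and vanishes at infinity. Since $|\Pi(m)-W|\le\delta$, it is homotopic
to $1/y$ and has degree one. Thus
\[
m(y)=\frac a{y-b},\qquad a\ne0,\quad|b|<1 .
\]
By \eqref{pP}, $p/\la$ tends to the mean of $y\,m(y)$ on the unit circle, which
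is $a$. Summing \eqref{neckEnergy} over dyadic annuli gives, for $R'\ge2$,
\[
\frac1\la\int_{R'\la<r<3\sqrt\sigma}r\,|\nn u|^2\,dx
\le\frac C{R'}+\frac{C\sigma^{5/4}}\la=\frac C{R'}+o(1).
\]
Therefore $\xi/\la$ tends to $\frac1{8\pi}\int y\,|\nn\Pi(m)|^2dy$. This equals
$b$, because $|\nn\Pi(m)|^2$ is radial about $b$ and has mass $8\pi$. We have
proved \eqref{profile}. If all the times are $0$, then \eqref{data} shows that
$a$ and $b$ are also the limits of $p^0/\la(0)$ and $\xi^0/\la(0)$.
\end{proof}

The first condition in \eqref{trap} is now controlled by the parameters.

\begin{lemma}\label{lemImprove}
If $|p_j-\la|\le\ve\la$ and $|\xi_j|\le\ve\la$ for all $j$ at some time
$t\le\bar t$, then $|u-U|\le\frac34\delta$ in $\bar\Omega$ at that time.
\end{lemma}

\begin{proof}
For $R\la\le|x-q_j|\le\sqrt T$, estimate \eqref{neck} gives
\[
|u-\ee|+|U-\ee|\le C/R+CT^{3/8}.
\]
Fix $R$ so that $C/R\le\delta/2$. For $|x-q_j|\le R\la$, \eqref{profile} and
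\eqref{mobius} give $|u-U|\le\delta/2+o(1)$. At the remaining points
$d\ge\sqrt T$ at all times, so $|u-u_0|\le C\sqrt T$ by \eqref{vbounded}, while
$|u_0-\ee|+|U-\ee|\le C/|\log T|$.
\end{proof}

\section{The reduced equations for the parameters}\label{secReduced}

The constant term and the center require only rough bounds.

\begin{lemma}\label{lemCenter}
We have $|\dot c_j|\le C\sigma^{-1/2}$ and $|\dot\xi_j|\le C\sigma^{1/4}$.
\end{lemma}

\begin{proof}
Since $r\pp_r\av w=2\av{\bar xf}$, we have
$\dot c=\av{w_t}-\av{\bar xf}/\sigma$, evaluated at $r=\sqrt\sigma$. The first
bound follows from \eqref{wcrude}.

Let $S_{il}=u_i\cdot u_l-\frac12\delta_{il}|\nn u|^2$ be the stress-energy
tensor. With summation over repeated indices, the flow gives
$\pp_lS_{il}=u_t\cdot u_i$, and hence
$\frac12\pp_t|\nn u|^2=\pp_i\pp_lS_{il}-|u_t|^2$ (compare \cite{SW}). For
$\phi=x\,\eta(x/\sqrt\sigma)$ we obtain
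\[
4\pi\dot\xi=\int\big(\tfrac12\phi_t|\nn u|^2+S_{il}\,\pp_i\pp_l\phi
-\phi\,|u_t|^2\big)\,dx .
\]
The functions $\phi_t$ and $\nn^2\phi$ are $O(\sigma^{-1/2})$ and are supported
in $2\sqrt\sigma\le r\le3\sqrt\sigma$. The energy in this annulus is
$O(\sigma^{3/4})$ by \eqref{neckEnergy}. The last term contributes
$O(\sqrt\sigma)$, because $|u_t|\le C/r$.
\end{proof}

The next proposition determines the blow-up rate.

\begin{prop}\label{propRate}
There are complex functions $\kappa_j(t)$ such that
\begin{equation}\label{pdot}
\dot p_j=\Big(\kappa_j(t)+O\Big(\frac{\log s}s\Big)\Big)\dot\la,
\qquad|\kappa_j(t)-1|\le C|\log T|^{-1/2}.
\end{equation}
If the solution is trapped on $[0,\bar t\,]$ for every $\bar t<T$, then
$\kappa_j(t)$ converges as $t\uparrow T$.
\end{prop}

\begin{proof}
For $\sigma/s\le\tau\le\sigma$ let $E=e^{-r^2/4\tau}$, and let
$d\nu_\tau=\frac r{2\tau}E\,dr$, a probability measure on $(0,\infty)$. Define
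\[
G(t,\tau)=\int_\sigma^1g\,d\nu_\tau,\qquad
A(t,\tau)=\int_\sigma^1g\,\log\frac r\sigma\,d\nu_\tau,\qquad
\kappa(t)=-8A\Big(t,\frac\sigma s\Big).
\]
We have $\log(r/\sigma)=\frac s2+\log(r/\sqrt\sigma)$ and
$|\log(r/\sqrt\sigma)|\le|\log(r/\sqrt\tau)|+\frac12\log s$. Thus \eqref{gn}
gives
\begin{equation}\label{AG}
|G|\le\frac Cs,\qquad A=\frac s2\,G+O\Big(\frac{\log s}s\Big).
\end{equation}
It also gives
\begin{equation}\label{nint}
\int_\sigma^1|n|\Big(1+\frac{sr^2}\tau\Big)E\,\frac{dr}r
\le C\Big(\frac\la\sigma+\frac{s\la}{\sqrt\tau}+s\,\sigma^{3/8}\Big)
\le\frac C{s^2}.
\end{equation}
At $r=1$ the functions $g$, $g_r$ and $n$ are bounded, by \eqref{wcrude}. All
boundary terms at $r=1$ below carry the factor $e^{-1/4\tau}$, and so they are
$O(\sigma)$.

\medskip\noindent
\emph{Step 1: $A$ is almost conserved.} Fix $0\le t_1\le t_2\le\bar t$. On
$[t_1,t_2]$ let
\[
\tau(t)=\frac{\sigma(t_2)}{s(t_2)}+t_2-t .
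\]
Since $\dot\tau=\dot\sigma=-1<\frac d{dt}(\sigma/s)$, we have
$\sigma/s\le\tau\le\sigma$ on this interval. The function
$\Gamma=\frac1{2\tau}E\log(r/\sigma)$ vanishes at $r=\sigma$ and satisfies, for
$\sigma\le r\le1$,
\[
(\pp_t+\Delta)\Gamma=\Big(\frac1\sigma-\frac1\tau\Big)\frac E{2\tau},
\qquad|\Gamma_r|\le\frac E{\tau r}\Big(1+\frac{sr^2}\tau\Big).
\]
By \eqref{system}, $rg_t=(rg_r-n/2)_r$. We differentiate
$A=\int_\sigma^1g\,\Gamma\,r\,dr$ and integrate by parts:
\[
\frac d{dt}A(t,\tau(t))=\Big(\frac1\sigma-\frac1\tau\Big)G
+\frac{e^{-\sigma^2/4\tau}}{2\tau}\,g(\sigma,t)
+\frac12\int_\sigma^1n\,\Gamma_r\,dr+O(\sigma).
\]
The last three terms are $O(\tau^{-1}s^{-2}\log s)$ by \eqref{gn} and
\eqref{nint}. Put $\beta=\log(\sigma/\tau)\ge0$, so that
$\dot\beta=1/\tau-1/\sigma\ge0$ and $1/\tau=\dot\beta+\dot s$. With \eqref{AG}
we get
\[
\Big|\frac d{dt}A(t,\tau(t))\Big|
\le C\,\frac{\dot\beta}s+C\,\frac{\log s}{s^2}\,\dot s .
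\]
Now $s\ge s(t_1)$ and $s\ge e^\beta$, so $1/s\le s(t_1)^{-1/2}e^{-\beta/2}$.
Integration yields
\begin{equation}\label{conserved}
\big|\kappa(t_2)+8A(t_1,\tau(t_1))\big|\le C\,s(t_1)^{-1/2}.
\end{equation}

\medskip\noindent
\emph{Step 2: the behavior of $\kappa$.} At $t=0$, formula \eqref{f0} gives
\[
g=-\frac1{4s^2}\Big(s+2\log\frac r{\sqrt\sigma}+O(1)\Big)
\qquad\text{for }\sigma\le r\le1 .
\]
The measure $\nu_\tau$ has mass $O(s\sigma)$ outside this interval. Hence
$G(0,\tau)=-\frac1{4s}+O(s^{-2}\log s)$, and
$A(0,\tau)=-\frac18+O(s^{-1}\log s)$ by \eqref{AG}. The bound on $\kappa-1$ is
now \eqref{conserved} with $t_1=0$.

If the solution is trapped up to time $T$, fix $t_1$ and let $t_2\uparrow T$.
Then $\tau(t_1)\to T-t_1$. By \eqref{conserved}, all limit points of
$\kappa(t_2)$ lie within $Cs(t_1)^{-1/2}$ of the single number
$-8A(t_1,T-t_1)$. Letting $t_1\uparrow T$ shows that $\kappa$ converges.

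\medskip\noindent
\emph{Step 3: the equation for $p$.} Now take $\tau=\sigma/s$, so that
$\frac s2p=\int_\sigma^1PE\,dr/r$ and
$|E_t|\le C\sigma^{-1}(r^2/\tau)E$. When we differentiate this integral, the
lower limit and $E_t$ contribute $O(\la/\sigma)=O(s^{-2})$, by \eqref{Pbound}.
Using \eqref{system} and \eqref{nint}, then integrating by parts and using
\eqref{gn}, we find
\[
\frac d{dt}\Big(\frac s2\,p\Big)=2\int_\sigma^1g_rE\,dr+O(s^{-2})
=2G+O\Big(\frac{\log s}{s^2}\Big).
\]
By \eqref{AG}, $2G=-\kappa/(2s)+O(s^{-2}\log s)$. By \eqref{pP},
$\dot s\,p=O(s^{-2})$. Therefore $\dot p=-\kappa s^{-2}+O(s^{-3}\log s)$, which
is \eqref{pdot}.
\end{proof}

\section{Adjustment of the initial parameters and conclusion}\label{secFinal}

We collect the normalized parameters in the vector
\[
Z(t;\zeta)=\Big(\frac{p_j-\la}{\ve\la},\ \frac{\xi_j}{\ve\la},\
\frac{c_j}{\sigma^{3/8}}\Big)_{j=1,\dots,k}\in\C^{3k}.
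\]

\begin{prop}\label{propShoot}
For every sufficiently small $T$ there is $\zeta\in\mathcal D$ whose solution
is trapped on $[0,\bar t\,]$ for every $\bar t<T$ and satisfies $|Z|<\frac12$
on $[0,T)$.
\end{prop}

\begin{proof}
For $\zeta\in\mathcal D$ let $[0,T_\zeta)$ be the largest subinterval of
$[0,T)$ starting at $0$ on which the solution is smooth and $|u-U|<\delta$.
Lemma \ref{lemData} and (F1) give $T_\zeta>0$. Suppose that $|Z|<\frac12$ on
all of $[0,T_\zeta)$. The solution is then trapped there, and
$|u-U|\le\frac34\delta$ by Lemma \ref{lemImprove}. If $T_\zeta<T$, then
\eqref{grad} and (F1) would allow us to enlarge the interval. So $T_\zeta=T$,
and $\zeta$ is as required.

Assume then, for a contradiction, that for every $\zeta$ there is a first time
$t_*(\zeta)\in[0,T_\zeta)$ at which $|Z|\ge\frac12$. We claim that
$|Z|>\frac12$ at all times slightly later than $t_*$. This is clear if
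$|Z(t_*)|>\frac12$. Otherwise the solution is trapped a little beyond $t_*$,
and some component $z=F/N$ of $Z$ has modulus $\frac12$ at $t_*$. Here $N$ is
the decreasing function $\ve\la$ or $\sigma^{3/8}$, and $F$ is $p_j-\la$,
$\xi_j$ or $c_j$. In each case Proposition \ref{propRate} or Lemma
\ref{lemCenter} gives $|\dot F|\le\frac14|\dot N|$ for small $T$. Hence at
$t_*$
\[
\frac d{dt}|z|\ge\frac{|z|\,|\dot N|-|\dot F|}N>0,
\]
which proves the claim.

The claim and (F1) show that $t_*$ is upper semicontinuous. It is lower
semicontinuous by (F1), since $|Z|<\frac12$ on $[0,t_*)$. Thus
$\Phi(\zeta)=Z(t_*(\zeta);\zeta)$ is a continuous map
$\mathcal D\to\C^{3k}$, and $|\Phi|\ge\frac12$. On the other hand, Lemma
\ref{lemBubble} and $c_j(0)=c_j^0$ give $|Z(0;\zeta)-\zeta|\le\frac14$ for
small $T$. On $\pp\mathcal D$ we therefore have $t_*=0$ and
$|\Phi(\zeta)-\zeta|\le\frac14$. So $\Phi$ has Brouwer degree one with respect
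to the origin and must vanish somewhere, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be the solution given by Proposition \ref{propShoot}. By Proposition
\ref{propRate}, $\kappa_j(t)$ has a limit close to $1$, which we write as
$\kappa_j^*e^{-i\alpha_j^*}$ with $\kappa_j^*>0$. Put $\la_j=\kappa_j^*\la$.
Since $|Z|<\frac12$, both $p_j$ and $\xi_j$ tend to zero as $t\uparrow T$.
Integrating \eqref{pdot} and the bound for $\dot\xi_j$ over $(t,T)$ gives
\[
\frac{p_j}\la\to\kappa_j^*e^{-i\alpha_j^*},\qquad
\frac{|\xi_j|}\la\le\frac{C\sigma^{5/4}}\la\to0 .
\]
By Lemma \ref{lemBubble},
\begin{equation}\label{innerLimit}
u(q_j+\la y,t)\to e^{J\alpha_j^*}W(y/\kappa_j^*)
\qquad\text{in }C^1_{\rm loc}(\R^2).
\end{equation}
Thus $|\nn u(q_j,t)|\to\infty$. By \eqref{grad}, $\nn u$ stays bounded near
every other point of $\bar\Omega$.

By \eqref{vbounded} and \eqref{grad}, $u(\cdot,t)$ converges to a map $u_*$ in
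$C^1$ on compact subsets of $\bar\Omega\setminus\{q_1,\dots,q_k\}$. Passing to
the limit in Lemma \ref{lemNeck} we get, for $0<\varrho\le1$,
\begin{equation}\label{ustar}
\|u_*-\ee\|_{L^\infty(B_\varrho(q_j))}+\|\nn u_*\|_{L^2(B_\varrho(q_j))}
\le C\varrho^{3/4}.
\end{equation}
Hence $u_*\in H^1(\Omega)\cap C(\bar\Omega)$, with $u_*(q_j)=\ee$.

Let $\mathcal E$ be the left side of \eqref{expansion}, and measure functions
on a set by the scale invariant norm $\|\cdot\|_{L^\infty}+\|\nn\cdot\|_{L^2}$.
Fix $R\ge2$ and $\varrho<1$, and let $t\uparrow T$. Outside the discs
$B_\varrho(q_j)$ we have $\mathcal E\to0$. Inside $B_\varrho(q_j)$ the terms of
the sum with index different from $j$ tend to zero. On $B_{R\la}(q_j)$ we then
have $\mathcal E\to0$ by \eqref{innerLimit} and \eqref{ustar}. On the annulus
$R\la<|x-q_j|<\varrho$ each of the functions
\[
u-\ee,\qquad u_*-\ee,\qquad W\Big(\frac{x-q_j}{\la_j}\Big)-\ee
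\]
has norm at most $C(R^{-1}+\varrho^{3/4})+o(1)$, by Lemma \ref{lemNeck},
\eqref{ustar} and the formula for $W$. Therefore
\[
\limsup_{t\uparrow T}\big(\|\mathcal E\|_{L^\infty(\Omega)}
+\|\nn\mathcal E\|_{L^2(\Omega)}\big)\le C(R^{-1}+\varrho^{3/4}).
\]
Letting $R\to\infty$ and $\varrho\to0$ proves \eqref{expansion}. The energy
density of the $j$-th bubble converges to $4\pi\delta_{q_j}$. The products of
its gradient with those of $u_*$ and of the other bubbles tend to zero in
$L^1$. This gives the last assertion of the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic partial
differential equations and quasiconformal mappings in the plane}. Princeton
University Press, 2009.

\bibitem{BHK} J. B. van den Berg, J. Hulshof, J. R. King, Formal asymptotics of
bubbling in the harmonic map heat flow. \emph{SIAM J. Appl. Math.} 63 (2003),
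1682--1717.

\bibitem{Chang} K.-C. Chang, Heat flow and boundary value problem for harmonic
maps. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 6 (1989), 363--395.

\bibitem{CDY} K.-C. Chang, W.-Y. Ding, R. Ye, Finite-time blow-up of the heat
flow of harmonic maps from surfaces. \emph{J. Differential Geom.} 36 (1992),
507--515.

\bibitem{DPW} J. D\'avila, M. del Pino, J. Wei, Singularity formation for the
two-dimensional harmonic map flow into $S^2$. \emph{Invent. Math.} 219 (2020),
345--466.

\bibitem{DV} J. D\'avila, E. Van Steirteghem, Stability of least-energy
solutions of the harmonic map flow from the plane into the 2-sphere.
arXiv:2611.01021.

\bibitem{DT} W.-Y. Ding, G. Tian, Energy identity for a class of approximate
harmonic maps from surfaces. \emph{Comm. Anal. Geom.} 3 (1995), 543--554.

\bibitem{GGT} M. Guan, S. Gustafson, T.-P. Tsai, Global existence and blow-up
for harmonic map heat flow. \emph{J. Differential Equations} 246 (2009), 1--20.

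\bibitem{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, Asymptotic stability,
concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and
Schr\"odinger maps on $\R^2$. \emph{Comm. Math. Phys.} 300 (2010), 205--242.

\bibitem{Hamilton} R. S. Hamilton, \emph{Harmonic maps of manifolds with
boundary}. Lecture Notes in Math. 471, Springer, 1975.

\bibitem{HLS} Y. He, Z. Li, C. Song, Refined analysis on finite-time
singularities of almost-holomorphic harmonic map flow. arXiv:2610.34132.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva,
\emph{Linear and quasilinear equations of parabolic type}. Amer. Math. Soc.,
1968.

\bibitem{LY} Q. Liu, Y. Yang, Rigidity of the harmonic map heat flow from the
sphere to compact K\"ahler manifolds. \emph{Ark. Mat.} 48 (2010), 121--130.

\bibitem{Merle} F. Merle, Solution of a nonlinear heat equation with
arbitrarily given blow-up points. \emph{Comm. Pure Appl. Math.} 45 (1992),
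263--300.

\bibitem{MZ} F. Merle, H. Zaag, Stability of the blow-up profile for equations
of the type $u_t=\Delta u+|u|^{p-1}u$. \emph{Duke Math. J.} 86 (1997),
143--195.

\bibitem{Qing} J. Qing, On singularities of the heat flow for harmonic maps
from surfaces into spheres. \emph{Comm. Anal. Geom.} 3 (1995), 297--315.

\bibitem{QT} J. Qing, G. Tian, Bubbling of the heat flows for harmonic maps
from surfaces. \emph{Comm. Pure Appl. Math.} 50 (1997), 295--310.

\bibitem{RS} P. Rapha\"el, R. Schweyer, Stable blowup dynamics for the
1-corotational energy critical harmonic heat flow. \emph{Comm. Pure Appl.
Math.} 66 (2013), 414--480.

\bibitem{RodS} I. Rodnianski, J. Sterbenz, On the formation of singularities in
the critical $O(3)$ $\sigma$-model. \emph{Ann. of Math.} 172 (2010), 187--242.

\bibitem{SY} R. Schoen, S.-T. Yau, On univalent harmonic maps between surfaces.
\emph{Invent. Math.} 44 (1978), 265--278.

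\bibitem{SW} C. Song, A. Waldron, Harmonic map flow for almost-holomorphic
maps. arXiv:2009.07242.

\bibitem{Struwe} M. Struwe, On the evolution of harmonic mappings of Riemannian
surfaces. \emph{Comment. Math. Helv.} 60 (1985), 558--581.

\bibitem{Topping} P. Topping, Rigidity in the harmonic map heat flow.
\emph{J. Differential Geom.} 45 (1997), 593--610.

\bibitem{WZZ} J. Wei, Q. Zhang, Y. Zhou, Finite-time singularity formations for
the Landau--Lifshitz--Gilbert equation in dimension two. arXiv:2210.05800.

\end{thebibliography}

\end{document}
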